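\documentclass[a4paper]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{conjecture*}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Transfinite diameter of real convex bodies]{Sharp inequalities for the transfinite diameter of real convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that ellipsoids have the least transfinite diameter among compact sets in $\RR^n$ of given volume, and the greatest among convex bodies whose polar difference body has given volume. For symmetric bodies the two inequalities refine the Blaschke-Santal\'o inequality. We also prove a Brunn-Minkowski inequality for the transfinite diameter of real convex bodies. The tools are monotone transport and the Robin indicatrix.
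\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\CC^n$ be compact. Its Siciak-Zaharjuta extremal function $V_K$ is the upper envelope of the plurisubharmonic (psh) functions $u\leq\log^+|z|+O(1)$ which are nonpositive on $K$. If $K$ is not pluripolar, the growth of the upper regularization $V_K^*$ is recorded by the \emph{Robin function}
$$
\rho_K(z)=\limsup_{|\lambda|\to\infty}\bigl[V_K^*(\lambda z)-\log|\lambda|\bigr]
$$
and the \emph{Robin indicatrix} $K_\rho=\{\rho_K\leq0\}$. For $n=1$ the indicatrix is a disk whose radius is the logarithmic capacity of $K$. For $n\geq2$ the number that replaces this radius is the Fekete-Leja \emph{transfinite diameter}
$$
\delta(K)=\lim_{k\to\infty}\Delta_k(K)^{1/l_k},\qquad
\Delta_k(K)=\max_{z_1,\dots,z_N\in K}\bigl|\det(z_i^\alpha)_{1\leq i\leq N,\ |\alpha|\leq k}\bigr|.
$$
Here $N=\binom{n+k}{k}$ and $l_k=\sum_{|\alpha|\leq k}|\alpha|$. Zaharjuta \cite{Z} proved that the limit exists, and Rumely \cite{Ru} expressed $-\log\delta(K)$ as a Monge-Amp\`ere energy of $\rho_K$.

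For a convex body $K\subset\RR^n\subset\CC^n$, Burns, Levenberg and Ma'u described $V_K$ through the maximal ellipses inscribed in $K$ (\cite{BLM1}, \cite{BLM2}). In \cite{BLM3} they studied its smoothness and related the equilibrium measures of $K$ and $K_\rho$. The underlying question is how the pluripotential theory of $K$ reflects its real geometry. For the transfinite diameter little has been known. On the line there is P\'olya's inequality
\begin{equation}\label{eq:polya}
\delta(K)\geq |K|/4\qquad(K\subset\RR\hbox{ compact}),
\end{equation}
with equality for intervals (\cite{Ra}, Theorem 5.3.2). In $\RR^n$, Benelkourchi, Jennane and Zeriahi \cite{BJZ} bounded the volume of a subset of a ball by a dimensional constant times a relative capacity. Bloom, Bos and Levenberg \cite{BBL} computed $\delta$ for the real ball and the simplex. We know of no earlier sharp comparison between $\delta$ and volume in $\RR^n$ for $n\geq2$.

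The goal of this paper is to prove such comparisons, from below and from above. Let $B=B_n$ be the closed unit ball of $\RR^n$ and let $|\cdot|$ denote volume. For a convex body $K$, let $K^\#$ be the polar of $\frac12(K-K)$. Thus $K^\#$ consists of the linear forms whose oscillation on $K$ is at most $2$, and it is the usual polar $K^\circ$ when $K=-K$. After recalling some background in section 2, we prove the two parts of the main theorem in sections 3 and 4.

\vskip6pt
\noindent{\bf Theorem \ref{thm:main}.} {\it Let $n\geq2$.
\begin{enumerate}
\item Every compact set $K\subset\RR^n$ satisfies
$\delta(K)\geq\delta(B)\,(|K|/|B|)^{1/n}$.
If $|K|>0$, equality holds if and only if $K$ is the union of a solid ellipsoid and a pluripolar set.
\item Every convex body $K\subset\RR^n$ satisfies
$\delta(K)\leq\delta(B)\,(|B|/|K^\#|)^{1/n}$.
Equality holds if and only if $K$ is an ellipsoid.
\end{enumerate}}
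\vskip6pt

For a symmetric convex body the theorem reads
\begin{equation}\label{eq:chain}
\frac{|K|}{|B|}\ \leq\ \Bigl(\frac{\delta(K)}{\delta(B)}\Bigr)^n\ \leq\ \frac{|B|}{|K^\circ|}.
\end{equation}
The inequality between the outer terms is that of Blaschke and Santal\'o (see \cite{S}). We do not use it, so (\ref{eq:chain}) gives a new proof of it for symmetric bodies and splits it into two sharp affine invariant inequalities. Another consequence is that, for every convex body in every dimension, $\delta(K)/\delta(B)$ lies between $(|K|/|B|)^{1/n}$ and four times this number (Corollary \ref{cor:free}).

In section 3 we place interpolation points on parallel hyperplanes, following Radon \cite{Rd} and Bos \cite{Bo}. The positions of the hyperplanes are drawn from a law which is optimal for the ball, and are then moved to $K$ by a monotone map. In section 4 we bound $\delta(K)$ by Vandermonde determinants of homogeneous polynomials on $K^\#$. These are estimated through an inequality for moment determinants which is sharp in each degree. Transporting one coordinate at a time goes back to Knothe \cite{Kn}, and the use of Jensen's inequality for the logarithmic kernel along a monotone map is familiar from one-variable potential theory (see \cite{LP}). The main point in both sections is an exact cancellation of the terms containing the derivative of the transport map.

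Finally, in section 5, we use the extremal ellipses and a duality for circled convex sets to study Minkowski sums.

\vskip6pt
\noindent{\bf Theorem \ref{thm:bm}.} {\it If $K_0,K_1\subset\RR^n$ are convex bodies, then
$$\delta(K_0+K_1)\geq\delta(K_0)+\delta(K_1).$$
Equality forces the Robin indicatrices of $K_0$ and $K_1$ to be homothetic. For symmetric bodies, equality holds if and only if $K_0$ and $K_1$ are homothetic.}
\vskip6pt

\noindent Inequalities of this type are due to Pommerenke \cite{P} for logarithmic capacity in the plane and to Borell \cite{B} for Newtonian capacity.

\section{Background}

This section collects the facts about $\delta$ and about extremal ellipses that we need. Put
$$
N^m_k=\binom{m+k}{k},\qquad M_k=N_k^{n-1},\qquad H_n=\sum_{j=1}^n\frac1j\quad(H_0=0).
$$
There are $M_k$ monomials of degree exactly $k$ in $n$ variables, so $l_k=\sum_{j\leq k}jM_j$. For a compact set $E\subset\CC^n$ let
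$$
\Delta_k^h(E)=\max_{z_1,\dots,z_{M_k}\in E}\bigl|\det(z_i^\alpha)_{1\leq i\leq M_k,\ |\alpha|=k}\bigr|.
$$
We use $d^c=i(\bar\partial-\partial)$. If $E$ is not pluripolar, $\omega_E$ denotes the current on $\PP^{n-1}$ whose pullback to $\CC^n\setminus\{0\}$ is $dd^c\rho_E/2\pi$.

\begin{theorem}\label{thm:known}
Let $E,F\subset\CC^n$ be compact.
\begin{enumerate}
\item $\delta$ is monotone and translation invariant, and $\delta(SE)=|\det S|^{1/n}\delta(E)$ for $S\in GL(n,\CC)$. If compact sets $E_j$ decrease to $E$, then $\delta(E_j)\to\delta(E)$.
\item If $E$ is circled, then $\delta(E)=\lim_k\Delta_k^h(E)^{1/(kM_k)}$. The unit ball of $\CC^n$ has $\delta=e^{(1-H_n)/2}$.
\item If $E$ and $F$ are not pluripolar, then
\begin{align}
\log\frac{\delta(F)}{\delta(E)}&=\frac1{n(2\pi)^n}\sum_{j=0}^n\int_{\CC^n}(V_E^*-V_F^*)\,(dd^cV_E^*)^j\wedge(dd^cV_F^*)^{n-j}\label{eq:BB}\\
&=\frac1n\sum_{j=0}^{n-1}\int_{\PP^{n-1}}(\rho_E-\rho_F)\,\omega_E^j\wedge\omega_F^{n-1-j}.\label{eq:Rumely}
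\end{align}
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) see \cite{DR} and \cite{RL}, Theorem 2.9; for (2) see \cite{J}. Formula (\ref{eq:BB}) is due to Berman and Boucksom \cite{BB}, and (\ref{eq:Rumely}) is Rumely's formula in the form given in section 3 of \cite{DR}.
\end{proof}

By part (1), both inequalities of Theorem \ref{thm:main}, and equality in them, are unaffected by affine changes of coordinates.

\begin{lemma}\label{lem:strict}
If $E\subset F$ are compact and nonpluripolar and $\delta(E)=\delta(F)$, then $V_E^*=V_F^*$.
\end{lemma}

\begin{proof}
We have $V_E^*\geq V_F^*$, so every term in (\ref{eq:BB}) vanishes. In particular $V_E^*=V_F^*$ almost everywhere for $(dd^cV_F^*)^n$. The domination principle (\cite{BT}, Lemma 6.5) gives $V_E^*\leq V_F^*$ everywhere.
\end{proof}

Suppose $p$ is continuous and positive on $\CC^n\setminus\{0\}$, $p(\lambda z)=|\lambda|p(z)$, and $\log p$ is psh; for instance, $p$ may be a norm. Then $E=\{p\leq1\}$ has $V_E=\log^+p$ and $\rho_E=\log p$. By the lemma, two nested sets of this kind with the same transfinite diameter coincide.

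Now let $K\subset\RR^n$ be a convex body; then $V_K$ is continuous. For $a\in\RR^n$ and $b\in\CC^n$, let $\mathcal E(a,b)=\{a+2\Re(b\zeta):|\zeta|=1\}$, a possibly degenerate ellipse.

\begin{theorem}\label{thm:ellipse}
Suppose $b\neq0$, $\mathcal E(a,b)\subset K$, and no $\mathcal E(a',rb)$ with $r>1$ is contained in $K$. Then $V_K(a+b\zeta+\bar b/\zeta)=\log|\zeta|$ for $|\zeta|\geq1$.
\end{theorem}

\begin{proof}
This is proved in sections 5 and 6 of \cite{BLM2}; see also section 2 of \cite{BLM3}.
\end{proof}

The next lemma restates this in the form we will use.

\begin{lemma}\label{lem:robin}
For a convex body $K\subset\RR^n$,
$$K_\rho=\{b\in\CC^n:\mathcal E(a,b)\subset K\hbox{ for some }a\in\RR^n\},\qquad\delta(K_\rho)=\delta(K).$$
\end{lemma}

\begin{proof}
The set $A$ on the right is the closed unit ball of a complex norm $p$. If $z\neq0$, any $z'$ equals $Sz$ for a linear map $S$ with $\|S-I\|\leq|z'-z|/|z|$, and $V_K(Sz)\leq V_K(z)+\max_KV_K\circ S$. Hence $V_K(z')-V_K(z)\to0$ if $z\to\infty$ and $z'-z$ stays bounded. Theorem \ref{thm:ellipse} now gives $\rho_K=0$ on $\partial A$. So $\rho_K=\log p=\rho_A$, and (\ref{eq:Rumely}) gives $\delta(A)=\delta(K)$.
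\end{proof}

Finally, we fix the constants
\begin{equation}\label{eq:const}
\kappa_n=\int_0^1\frac{1-s^n}{1-s^2}\,ds=n\int_0^1s^{n-1}\phi(s)\,ds,\qquad
\lambda_n=-\frac1n\sum_{j=1}^n\kappa_j,
\end{equation}
where $\phi(s)=\frac12\log\frac{1+s}{1-s}$. Thus $\kappa_1=\log2$ and $\kappa_2=1$. It will turn out that $\lambda_n=\log\delta(B_n)$.

\section{The transfinite diameter and the volume}

Let $n\geq2$. Write points of $\RR^n$ as $(t,y)\in\RR\times\RR^{n-1}$, and let $K_t=\{y:(t,y)\in K\}$.

\subsection{Points on parallel hyperplanes}

Given $t_0,\dots,t_k$ with each $K_{t_j}$ nonempty, choose $M_j$ points of $K_{t_j}$ which realize $\Delta_j(K_{t_j})$. The polynomials
$$
y^\beta\prod_{j<l\leq k}(t-t_l),\qquad 0\leq j\leq k,\quad|\beta|\leq j,
$$
are obtained from the monomials of degree at most $k$ by a unitriangular change of basis. Those with index $j$ vanish on the hyperplanes $t=t_l$, $l>j$. So the Vandermonde matrix is block triangular in this basis, and
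\begin{equation}\label{eq:radon}
\Delta_k(K)\ \geq\ \prod_{j=0}^k\Delta_j(K_{t_j})\prod_{j<l}|t_j-t_l|^{M_j}.
\end{equation}

\begin{lemma}\label{lem:slice}
Let $K\subset\RR^n$ be compact. Let $\mu$ be a probability measure on $[0,1]\times\RR$, with variables $(s,t)$, whose first marginal is Lebesgue measure. Suppose that $K_t\neq\emptyset$ almost surely and that $\log|t-t'|\in L^1(\mu\otimes\mu)$. If $\psi$ is a Borel function with $\psi(t)\leq\log\delta(K_t)$, then
$$
\frac n{n+1}\log\delta(K)\ \geq\ (n-1)\int s^n\psi(t)\,d\mu+n\iint_{s<s'}s^{n-1}\log|t-t'|\,d\mu\,d\mu.
$$
\end{lemma}

\begin{proof}
The unions of the closed dyadic cubes of side $2^{-i}$ meeting $K$ decrease to $K$, and the hypotheses persist when $K$ is enlarged. By Theorem \ref{thm:known}(1) we may therefore assume that $K$ is a finite union of such cubes. Then there are only finitely many nonempty slices, and each has positive transfinite diameter. Hence, uniformly in $t$,
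$$
\log\Delta_j(K_t)=\frac{(n-1)j^n}{n!}\log\delta(K_t)+o(j^n).
$$
For $0\leq j\leq k$ choose $(s_j,t_j)$ independently, according to $\mu$ conditioned on $j\leq(k+1)s<j+1$. Take the logarithm of (\ref{eq:radon}), take expectations, and multiply by $n!/k^{n+1}$. Since $n!\,l_k/k^{n+1}\to n/(n+1)$ and $M_j\sim j^{n-1}/(n-1)!$, the result follows by dominated convergence.
\end{proof}

\subsection{The law adapted to the ball}

For $0<s<1$ put $a_s=\sqrt{1-s^2}$ and
$$
d\nu_s(x)=\frac{s\,dx}{\pi(1-x^2)\sqrt{a_s^2-x^2}},\qquad|x|<a_s.
$$
Let $d\nu(s,x)=d\nu_s(x)\,ds$. With $r=\sqrt{1-x^2}$, integration in $s$ shows that
\begin{equation}\label{eq:musigma}
m_\sigma:=\int_\sigma^1\nu_s\,ds=\frac{\sqrt{r^2-\sigma^2}}{\pi r^2}\,dx\quad\hbox{on }[-a_\sigma,a_\sigma].
\end{equation}
In particular, the second marginal $m_0$ of $\nu$ is the arcsine distribution.

\begin{lemma}\label{lem:pot}
Each $\nu_s$ is a probability measure, and
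\begin{align}
\int\log|x-x'|\,d\nu_s(x')&=\tfrac12\log(1-x^2)-\phi(s)\qquad(|x|\leq a_s),\label{eq:pot}\\
\int\tfrac12\log(1-x^2)\,d\nu_s(x)&=\log\frac{2s}{1+s}.\label{eq:mean}
\end{align}
\end{lemma}

\begin{proof}
Put $x=a_s\cos\theta$, $0<\theta<\pi$, and $\tau=(1-s)/(1+s)$. Then
$$
\sqrt{1-x^2}=\frac{1+s}2|1-\tau e^{2i\theta}|,\qquad
d\nu_s=\frac{1-\tau^2}{|1-\tau e^{2i\theta}|^2}\frac{d\theta}\pi=\Bigl(1+2\sum_{j\geq1}\tau^j\cos2j\theta\Bigr)\frac{d\theta}\pi.
$$
So $\nu_s$ has mass one, and the Poisson formula gives $\int\log|1-\tau e^{2i\theta}|\,d\nu_s=\log(1-\tau^2)$. This is (\ref{eq:mean}). From the expansion
$$\log|x-x'|=\log\frac{a_s}2-2\sum_{j\geq1}\frac{\cos j\theta\cos j\theta'}{j},$$
the potential in (\ref{eq:pot}) equals $\log(a_s/2)+\log|1-\tau e^{2i\theta}|$, as required.
\end{proof}

For $u\in L^1(-1,1)$, let $u[x,x']$ denote the mean of $u$ over the interval between $x$ and $x'$. The following identity is the reason for our choice of $\nu$.

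\begin{lemma}\label{lem:cancel}
For every $u\in L^1(-1,1)$,
$$
n\iint_{s<s'}s^{n-1}u[x,x']\,d\nu\,d\nu=\int s^nu(x)\,d\nu=c_n\int_{-1}^1u(x)(1-x^2)^{(n-1)/2}\,dx,
$$
where $c_n=\frac n\pi\int_0^1\sigma^{n-1}\sqrt{1-\sigma^2}\,d\sigma$.
\end{lemma}

\begin{proof}
Each expression is the integral of $u$ against a finite positive measure on $[-1,1]$, so we may assume that $u=v'$ with $v$ smooth. The second equality follows from
$$
\int_0^r\frac{s^{n+1}\,ds}{\pi r^2\sqrt{r^2-s^2}}=\frac{r^{n-1}}\pi\int_0^1\frac{\sigma^{n+1}\,d\sigma}{\sqrt{1-\sigma^2}}=c_nr^{n-1}.
$$
For the first, write $m_\sigma=m_0-\int_0^\sigma\nu_s\,ds$. The potential of $m_0$ is constant on $[-1,1]$. So by (\ref{eq:pot}), on the support of $m_\sigma$,
$$\int\log|x-x'|\,dm_\sigma(x')=\hbox{const}-\frac\sigma2\log(1-x^2).$$
Differentiating, the principal value of $\int dm_\sigma(x')/(x-x')$ there is $\sigma x/r^2$. For $\sigma>0$ the density of $m_\sigma$ is bounded, so the truncated integrals converge in $L^2$, and
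$$
\frac12\iint\frac{v(x)-v(x')}{x-x'}\,dm_\sigma\,dm_\sigma=\int v(x)\frac{\sigma x}{r^2}\,dm_\sigma.
$$
Since $\min(s,s')^{n-1}=(n-1)\int_0^{\min(s,s')}\sigma^{n-2}d\sigma$, the first expression in the lemma equals
$$
\frac{n(n-1)}2\int_0^1\sigma^{n-2}\iint\frac{v(x)-v(x')}{x-x'}\,dm_\sigma\,dm_\sigma\,d\sigma
=(n-1)c_n\int_{-1}^1v(x)\,x\,r^{n-3}\,dx,
$$
where we used (\ref{eq:musigma}). An integration by parts turns this into $c_n\int v'r^{n-1}dx$.
\end{proof}

\subsection{Transport to a compact set}

If $T$ is strictly increasing on an interval and $\log T'$ is locally integrable, put
\begin{equation}\label{eq:J}
J_T(x,x')=\log\frac{T(x)-T(x')}{x-x'}-(\log T')[x,x'].
\end{equation}
We have $T(x)-T(x')\geq\int_{x'}^xT'$ for $x'<x$. So Jensen's inequality gives $J_T\geq0$, with equality only if $T$ is affine between $x'$ and $x$. Thus $J_T=0$ almost everywhere only if $T$ is affine.

\begin{proposition}\label{prop:lower}
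Let $n\geq1$ and let $K\subset\RR^n$ be compact, with $|K|>0$. Then
\begin{equation}\label{eq:lower}
\log\delta(K)\geq\lambda_n+\frac1n\log\frac{|K|}{|B_n|}.
\end{equation}
If $n\geq2$ and equality holds, then $K$ is the union of an ellipsoid and a pluripolar set.
\end{proposition}

\begin{proof}
For $n=1$ this is (\ref{eq:polya}). Let $n\geq2$, assume (\ref{eq:lower}) in dimension $n-1$, and scale so that $|K|=|B_n|$. Put
$$f(t)=|K_t|,\qquad f_0(x)=|B_{n-1}|(1-x^2)^{(n-1)/2}.$$
For $|x|<1$ let $T(x)$ be the least number with $\int_{-\infty}^{T(x)}f=\int_{-1}^xf_0$. Then $T$ is bounded and strictly increasing, and it pushes $f_0\,dx$ forward to $f\,dt$. In particular, preimages of null sets under $T$ are null. So the chain rule applies almost everywhere and gives
$$f(T(x))\,T'(x)=f_0(x).$$
As $f$ is bounded and $T'$ is integrable, $\log T'\in L^1(-1,1)$. The boundedness of $f$ also gives $|T(x)-T(x')|\geq c|x-x'|^{(n+1)/2}$ for some $c>0$.

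Let $\mu$ be the image of $\nu$ under $(s,x)\mapsto(s,T(x))$. It satisfies the hypotheses of Lemma \ref{lem:slice}, because $m_0$ has finite logarithmic energy. By induction we may take $\psi=\lambda_{n-1}+\frac1{n-1}\log(f/|B_{n-1}|)$. Then, almost everywhere,
\begin{align*}
(n-1)\psi(T(x))&=(n-1)\lambda_{n-1}+\tfrac{n-1}2\log(1-x^2)-\log T'(x),\\
\log|T(x)-T(x')|&=\log|x-x'|+(\log T')[x,x']+J_T(x,x').
\end{align*}
Insert these in Lemma \ref{lem:slice}. The two terms containing $\log T'$ cancel, by Lemma \ref{lem:cancel}. For $s<s'$ the support of $\nu_{s'}$ lies in that of $\nu_s$, so Lemma \ref{lem:pot} gives
$$
\iint\log|x-x'|\,d\nu_s\,d\nu_{s'}=\log\frac{2s'}{1+s'}-\phi(s).
$$
We obtain
$$
\frac n{n+1}\log\delta(K)\geq\frac{n-1}{n+1}\lambda_{n-1}+n\int_0^1s^n\log\frac{2s}{1+s}\,ds-n\int_0^1s^{n-1}(1-s)\phi(s)\,ds+\mathcal J,
$$
where $\mathcal J=n\iint_{s<s'}s^{n-1}J_T(x,x')\,d\nu\,d\nu\geq0$. Let $I=\int_0^1s^n(1+s)^{-1}ds$. Integration by parts gives
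$$
(n+1)\int_0^1s^n\log\frac{2s}{1+s}\,ds=-I,\qquad\int_0^1\bigl(s^n(1-s)\bigr)'\phi(s)\,ds=-I.
$$
The second identity says that $(n+1)\int_0^1s^{n-1}(1-s)\phi\,ds=\kappa_n/n-I$. Therefore
$$
n\log\delta(K)\geq(n-1)\lambda_{n-1}-\kappa_n+(n+1)\mathcal J=n\lambda_n+(n+1)\mathcal J,
$$
which proves (\ref{eq:lower}).

Suppose equality holds. Then $\mathcal J=0$, so $J_T=0$ almost everywhere and $T$ is affine. Equality also holds for all affine images of $K$. Hence every one-dimensional marginal of the uniform distribution on $K$ is an affine image of the corresponding marginal for $B$. Choose affine coordinates in which these two uniform distributions have the same mean and covariance. Then all their one-dimensional marginals agree, so the distributions agree. As $K$ is closed, $B\subset K$ and $|K|=|B|$. Now $e^{\lambda_n}\leq\delta(B)\leq\delta(K)=e^{\lambda_n}$, and Lemma \ref{lem:strict} gives $V_K^*=V_B$. Since $V_B>0$ off $B$, the set $K\setminus B$ lies in $\{V_K<V_K^*\}$. This set is negligible, hence pluripolar (\cite{Kl}, Chapter 4).
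\end{proof}

\section{The transfinite diameter and the polar body}

The upper bound for $\delta(K)$ will come from a lower bound for $\Delta_k^h(K^\#)$. We work in an affine chart, where homogeneous polynomials of degree $k$ in $m+1$ variables become polynomials of degree at most $k$ on $\RR^m$.

\subsection{Moment determinants}

Let $\br x=(1+|x|^2)^{1/2}$. For $m,k\geq0$ put
$$
W_{m,k}(x)=\br x^{-2k-m-1}\quad(x\in\RR^m),\qquad q_{m,k}=1+\frac{2k}{m+1},
$$
and let $f_m$ be the probability density proportional to $W_{m,0}$. Let $\calW_{m,k}$ be the class of continuous functions $W$ on $\RR^m$ with $W\asymp W_{m,k}$, that is, with $W/W_{m,k}$ bounded between positive constants. For $W\in\calW_{m,k}$ and a probability density $f\in\calW_{m,0}$, define
\begin{align*}
D_k(W)&=\det\Bigl(\int x^{\alpha+\beta}W\,dx\Bigr)_{|\alpha|,|\beta|\leq k},\\
\Phi_{m,k}(W,f)&=\log D_k(W)-N^m_k\int f\log\frac W{f^{q_{m,k}}}\,dx,\\
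\Psi_{m,k}(W,f)&=\Phi_{m,k}(W,f)-\Phi_{m,k}(W_{m,k},f_m).
\end{align*}
Multiplying $W$ by a constant does not change $\Phi_{m,k}$. We regard $\RR^0$ as a point of mass one, so $\Phi_{0,k}=0$. Our aim is to show that $\Psi_{m,k}\geq0$.

Fix $m\geq1$ and $k$, and abbreviate $N=N^m_k$, $q=q_{m,k}$, $r_j=N^{m-1}_{k-j}$. Counting monomials gives $\sum_{j=0}^kr_j=N$ and $\sum_{j=0}^kjr_j=kN/(m+1)$. Hence
\begin{equation}\label{eq:count}
\sum_j(2j+1)r_j=\sum_jq_{m-1,k-j}\,r_j=Nq.
\end{equation}
For a weight $w$ on $\RR$, let $\chi_j(w)$ be the minimum of $\int p^2w$ over monic polynomials $p$ of degree $j$. Then $D_j(w)=\chi_0(w)\cdots\chi_j(w)$. Put
$$w_0(t)=\br t^{-2k-m-1},\qquad\gamma_j=\chi_j(w_0)\quad(0\leq j\leq k).$$
Let $p_j$ be the monic orthogonal polynomials of $w_0$, and let $g_0$ be the probability density on $\RR$ proportional to $\br t^{-m-1}$. We write $x=(x',t)\in\RR^{m-1}\times\RR$.

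\begin{lemma}\label{lem:fibre}
For $W\in\calW_{m,k}$ let $W_j(x')=\chi_j(W(x',\cdot))$. Then $W_j\in\calW_{m-1,k-j}$ and
\begin{equation}\label{eq:fibre}
D_k(W)\geq\prod_{j=0}^kD_{k-j}(W_j).
\end{equation}
For $W=W_{m,k}$ we have $W_j=\gamma_jW_{m-1,k-j}$, and equality holds. Moreover,
\begin{equation}\label{eq:addition}
\sum_{j=0}^kr_j\,p_j(t)^2w_0(t)/\gamma_j=Ng_0(t).
\end{equation}
\end{lemma}

\begin{proof}
The substitution $t\mapsto\br{x'}t$ gives the formula for $W_j$ when $W=W_{m,k}$. In general $W_j\asymp W_{m-1,k-j}$, since $\chi_j$ is monotone in the weight. Also $W_j$ is continuous, being a quotient of determinants of moments.

Order the monomials $x'^\beta t^j$, $|\beta|+j\leq k$, first by $j$ and then by $\beta$. Then $D_k(W)$ is the product of the squared $L^2(W)$ distances from each monomial to the span of its predecessors. Subtracting an element of this span from $x'^\beta t^j$ leaves a polynomial $Q(x')t^j+(\hbox{lower powers of }t)$, where $Q$ is $x'^\beta$ plus earlier monomials. Its squared norm is at least $\int Q^2W_j\,dx'$. This proves (\ref{eq:fibre}).

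Since $p_j$ has the parity of $j$, the function $P_j(x',t)=\br{x'}^jp_j(t/\br{x'})$ is a polynomial of total degree $j$. For $W=W_{m,k}$ the product $QP_j$ attains the bound just found, so equality holds in (\ref{eq:fibre}).

The map $x\mapsto(1,x)/\br x$ identifies the polynomials of degree at most $k$ in $L^2(W_{m,k})$ with the homogeneous polynomials of degree $k$ in $L^2(S^m)$. By rotation invariance, every real orthonormal basis $\{u_i\}$ therefore satisfies
\begin{equation}\label{eq:rot}
\sum_iu_i^2\,W_{m,k}=Nf_m.
\end{equation}
Take the basis $Q_{j,l}P_j$, where $\{Q_{j,l}\}_l$ is an orthonormal basis of the polynomials of degree at most $k-j$ in $L^2(W_j)$. By (\ref{eq:rot}) in dimension $m-1$ we have $\gamma_j\sum_lQ_{j,l}(0)^2=r_jf_{m-1}(0)$. Since $f_m(0,t)=f_{m-1}(0)g_0(t)$, setting $x'=0$ in (\ref{eq:rot}) gives (\ref{eq:addition}).
\end{proof}

For a continuous $w\asymp w_0$ and a continuous probability density $g\asymp g_0$ on $\RR$, put
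$$
\Theta(w,g)=\sum_{j=0}^kr_j\log\chi_j(w)-N\int g\log\frac w{g^q}\,dt.
$$
By (\ref{eq:count}), $\Theta$ is unchanged if $w$ is multiplied by a constant, or if $w(t)$ and $g(t)$ are replaced by $w(t/c)$ and $g(t/c)/c$. By a \emph{Cauchy law} we mean an affine image of $dt/(\pi(1+t^2))$.

\begin{lemma}\label{lem:line}
We have $\Theta(w,g)\geq\Theta(w_0,g_0)$. If $m=1$ and $g$ is not a Cauchy density, then the difference is at least $\epsilon k^2$ for $k\geq k_0$, where $\epsilon>0$ and $k_0$ depend only on $g$.
\end{lemma}

\begin{proof}
Let $T$ be the increasing $C^1$ diffeomorphism of $\RR$ with $(g\circ T)\,T'=g_0$. Comparing the tails of $g$ and $g_0$ gives $\br{T(t)}\asymp\br t$, and hence $T'\asymp1$. So the function $J_T$ of (\ref{eq:J}) is bounded. Let $v$ be a primitive of $\log T'$; then $v=O(\br t)$.

We use the standard facts on orthogonal polynomial ensembles (\cite{D}, Chapters 3 and 5). First,
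$$
D_j(w)=\frac1{(j+1)!}\int_{\RR^{j+1}}\prod_{a<b}(t_a-t_b)^2\prod_aw(t_a)\,dt.
$$
Let $\EE_j$ be the expectation for the probability density proportional to this integrand with $w=w_0$. Its one-point function is $R_j=\sum_{i\leq j}p_i^2w_0/\gamma_i$. Substitute $T(t_a)$ for $t_a$ in $D_j(w)$ and apply Jensen's inequality:
\begin{multline*}
\log\frac{D_j(w)}{D_j(w_0)}\geq\EE_j\sum_{a\neq b}J_T(t_a,t_b)+\int R_j\log\frac{w\circ T}{w_0}\,dt\\
+\EE_j\Bigl[\sum_{a\neq b}\frac{v(t_a)-v(t_b)}{t_a-t_b}+\sum_av'(t_a)\Bigr].
\end{multline*}
Integrate by parts in each $t_a$. There are no boundary terms, because $v(t)t^{2j}w_0(t)\to0$ at infinity. This shows that the last expectation equals
$$-\int R_j\,v\,\frac{w_0'}{w_0}\,dt=-q\int R_j\,v\,\frac{g_0'}{g_0}\,dt.$$

Put $d_j=r_j-r_{j+1}$, with $r_{k+1}=0$. These numbers are nonnegative. Summation by parts gives $\sum r_j\log\chi_j=\sum d_j\log D_j$, and (\ref{eq:addition}) gives $\sum d_jR_j=Ng_0$. Therefore
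\begin{multline*}
\sum_jr_j\log\frac{\chi_j(w)}{\chi_j(w_0)}\geq\sum_jd_j\,\EE_j\sum_{a\neq b}J_T(t_a,t_b)\\
+N\int g_0\log\frac{w\circ T}{w_0}\,dt+Nq\int g_0\log T'\,dt.
\end{multline*}
As $T'=g_0/(g\circ T)$, the last two terms add up to $N\int g\log(w/g^q)-N\int g_0\log(w_0/g_0^q)$. Thus
$$
\Theta(w,g)-\Theta(w_0,g_0)\geq\sum_jd_j\,\EE_j\sum_{a\neq b}J_T(t_a,t_b)\geq0.
$$

If $m=1$, then $d_k=1$, the other $d_j$ vanish, and $R_k=(k+1)g_0$. The two-point function for $\EE_k$ is $R_k(t)R_k(t')$ minus a nonnegative function of total integral $k+1$. So the difference is at least
$$(k+1)^2\iint J_T(t,t')g_0(t)g_0(t')\,dt\,dt'-(k+1)\sup J_T.$$
Here $g_0$ is the standard Cauchy density and $T$ depends only on $g$. The double integral is positive unless $T$ is affine.
\end{proof}

\begin{proposition}\label{prop:moment}
Let $m\geq1$, let $W\in\calW_{m,k}$, and let $f\in\calW_{m,0}$ be a probability density. Then $\Psi_{m,k}(W,f)\geq0$. If the marginal of $f$ in the first variable is not a Cauchy law, then $\Psi_{m,k}(W,f)\geq\epsilon k^{m+1}$ for $k\geq k_0$, where $\epsilon>0$ and $k_0$ depend only on $f$.
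\end{proposition}

\begin{proof}
Write $f(x',t)=\tilde f(x')g_{x'}(t)$, where $\tilde f\in\calW_{m-1,0}$ is the marginal density. From the definitions and (\ref{eq:count}),
\begin{multline*}
\Phi_{m,k}(W,f)=\Bigl[\log D_k(W)-\sum_j\log D_{k-j}(W_j)\Bigr]\\
+\sum_j\Phi_{m-1,k-j}(W_j,\tilde f)+\int\Theta(W(x',\cdot),g_{x'})\tilde f(x')\,dx'.
\end{multline*}
All the integrals converge, since the logarithms that occur are $O(1+\log\br x)$. The bracket is nonnegative by Lemma \ref{lem:fibre}. For the pair $(W_{m,k},f_m)$ the bracket vanishes, $\tilde f=f_{m-1}$, and the value of $\Theta$ is $\Theta(w_0,g_0)$ for every $x'$, by scaling. Subtracting, we get
$$
\Psi_{m,k}(W,f)\geq\sum_{j=0}^k\Psi_{m-1,k-j}(W_j,\tilde f)+\int\bigl[\Theta(W(x',\cdot),g_{x'})-\Theta(w_0,g_0)\bigr]\tilde f(x')\,dx'.
$$
For $m=1$ the sum vanishes, and both assertions follow from Lemma \ref{lem:line}. For $m\geq2$ the integral is nonnegative by that lemma, and both assertions follow by induction. For the second, use the terms with $j\leq k/2$ and note that $f$ and $\tilde f$ have the same first marginal.
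\end{proof}

We also need the size of the model determinant.

\begin{lemma}\label{lem:size}
For $n\geq1$,
$$
e_n:=\lim_{k\to\infty}\frac{\log D_k(W_{n-1,k})}{2kM_k}=-\lambda_n-(H_n-1)-\log2.
$$
\end{lemma}

\begin{proof}
Both sides vanish for $n=1$. Let $m=n-1\geq1$. The $p_j$ are pseudo-Jacobi polynomials, and their three-term recurrence (\cite{KLS}, section 9.9) gives
$$
\frac{\gamma_i}{\gamma_{i-1}}=\frac{i(2k+m+1-i)}{(2k-2i+m)(2k-2i+m+2)},\qquad1\leq i\leq k.
$$
Also $\log\gamma_0=O(\log k)$. By the case of equality in Lemma \ref{lem:fibre},
$$
\log D_k(W_{m,k})=\sum_{j=0}^k\log D_j(W_{m-1,j})+N^m_k\log\gamma_0+\sum_{i=1}^kN^m_{k-i}\log\frac{\gamma_i}{\gamma_{i-1}}.
$$
Divide by $2kM_k\sim2k^n/(n-1)!$. The last sum becomes a Riemann sum in $s=1-i/k$, with only logarithmic singularities. By induction the limit $e_n$ exists, and
$$
ne_n-(n-1)e_{n-1}=\frac n2\int_0^1s^{n-1}\log\frac{1-s^2}{4s^2}\,ds=\kappa_n-H_{n-1}-\log2.
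$$
Here we used $\frac12\log(1-s^2)=\phi(s)+\log(1-s)$ and $n\int_0^1s^{n-1}\log(1-s)\,ds=-H_n$. The formula follows from $\sum_{j=1}^nH_{j-1}=n(H_n-1)$.
\end{proof}

\subsection{Chebyshev polynomials of linear forms}

Let $K\subset\RR^n$ be a convex body, $n\geq2$, with support function $h_K$. The norm with unit ball $K^\#$ is $\|\xi\|=\frac12(h_K(\xi)+h_K(-\xi))$.

\begin{proposition}\label{prop:upper}
We have
\begin{equation}\label{eq:upper}
\log\delta(K)\leq\lambda_n-\frac1n\log\frac{|K^\#|}{|B|}.
\end{equation}
If equality holds, then $K^\#$ is an ellipsoid.
\end{proposition}

\begin{proof}
For $\xi\in K^\#$ the affine function $\ell_\xi(x)=\xi\cdot x-\frac12(h_K(\xi)-h_K(-\xi))$ maps $K$ into $[-1,1]$. For each $j\geq1$ choose a set $\Xi_j\subset K^\#$ of $M_j$ points realizing $\Delta_j^h(K^\#)$. Let $C_j$ be the Chebyshev polynomial of degree $j$. Consider the constant $1$ together with the polynomials $C_j\circ\ell_\xi$, for $1\leq j\leq k$ and $\xi\in\Xi_j$. These $N^n_k$ polynomials are bounded by $1$ on $K$. The part of highest degree of $C_j\circ\ell_\xi$ is
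$$2^{j-1}(\xi\cdot x)^j=2^{j-1}\sum_{|\alpha|=j}\binom j\alpha\xi^\alpha x^\alpha,$$
so their coefficient matrix is block triangular. Evaluate them at points realizing $\Delta_k(K)$ and apply Hadamard's inequality:
\begin{equation}\label{eq:hadamard}
\Delta_k(K)\prod_{j=1}^k\Bigl[2^{(j-1)M_j}\Delta_j^h(K^\#)\prod_{|\alpha|=j}\binom j\alpha\Bigr]\leq(N^n_k)^{N^n_k/2}.
\end{equation}
The logarithm of the right side is $o(l_k)$. By Stirling's formula, $(jM_j)^{-1}\sum_{|\alpha|=j}\log\binom j\alpha$ tends to the mean of $-\sum\theta_i\log\theta_i$ over the simplex of probability vectors in $\RR^n$. This mean is $H_n-1$.

It remains to estimate $\Delta_j^h(K^\#)$. For $x\in\RR^{n-1}$ put
$$
W(x)=\|(1,x)\|^{-2j-n},\qquad f(x)=\frac{\|(1,x)\|^{-n}}Z,\qquad Z=\int\|(1,x)\|^{-n}dx=\frac n2|K^\#|.
$$
With $\xi_i=(1,x_i)/\|(1,x_i)\|\in K^\#$, expansion of the Gram determinant gives
$$
D_j(W)=\frac1{M_j!}\int\det(\xi_i^\alpha)_{|\alpha|=j}^2\prod_{i=1}^{M_j}\|(1,x_i)\|^{-n}dx_i\leq Z^{M_j}\Delta_j^h(K^\#)^2.
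$$
On the other hand $W=(Zf)^q$, where $q=q_{n-1,j}=1+2j/n$. The same holds for the ball. So, by the definition of $\Psi$,
\begin{equation}\label{eq:Dj}
\log D_j(W)=\log D_j(W_{n-1,j})+M_j\Bigl(1+\frac{2j}n\Bigr)\log\frac{|K^\#|}{|B|}+\Psi_{n-1,j}(W,f).
\end{equation}
Proposition \ref{prop:moment} and Lemma \ref{lem:size} now yield
$$
\liminf_{j\to\infty}\frac{\log\Delta_j^h(K^\#)}{jM_j}\geq-\lambda_n-(H_n-1)-\log2+\frac1n\log\frac{|K^\#|}{|B|}.
$$
The inequality is strict unless the first marginal of $f$ is a Cauchy law. Since $l_k=\sum jM_j$, substitution in (\ref{eq:hadamard}) proves (\ref{eq:upper}), with the same condition for strictness.

Suppose equality holds; then it holds for all linear images of $K$. Let $X=(X_0,\dots,X_{n-1})$ be uniformly distributed in $K^\#$. The density of $(X_1,\dots,X_{n-1})/X_0$ is $f$. It follows that $\ell_1(X)/\ell_0(X)$ has a Cauchy law for any two independent linear forms $\ell_0,\ell_1$. Such a law is the harmonic measure of the upper half plane at some point $z$. Hence the function $\mathcal N(\ell)=\exp\EE\log|\ell(X)|$ satisfies
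\begin{equation}\label{eq:cauchy}
\mathcal N(a\ell_1+b\ell_0)=\mathcal N(\ell_0)\,|az+b|\qquad(a,b\in\RR).
\end{equation}
So $\mathcal N$ is a Euclidean norm on every plane, and by the parallelogram law it is a Euclidean norm. After a linear change of coordinates it is the standard one. By (\ref{eq:cauchy}), $\mathcal N$ determines $z$. Thus each ratio $\ell_1(X)/\ell_0(X)$ has the same law as it does for the ball. Taking $\ell_0(X)=X_0$, we see that $f$ and $f_{n-1}$ have the same one-dimensional marginals in all directions. So $f=f_{n-1}$, and $K^\#$ is a ball.
\end{proof}

\begin{remark}\rm
Formula (\ref{eq:Dj}) and Proposition \ref{prop:moment} give a sharp statement in each degree $j$. Among origin-symmetric convex bodies $L\subset\RR^n$ of given volume, centered ellipsoids minimize
$$\det\Bigl(\int_L\xi^{\alpha+\beta}d\xi\Bigr)_{|\alpha|=|\beta|=j}.$$
Indeed, for $L=K^\#$ this matrix is $2/(2j+n)$ times the one defining $D_j(W)$. The case $j=1$ is Blaschke's classical inequality for the ellipsoid of inertia.
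\end{remark}

\subsection{The two inequalities together}

Since $B^\#=B$, Propositions \ref{prop:lower} and \ref{prop:upper} give $\delta(B_n)=e^{\lambda_n}$. This recovers, in the form (\ref{eq:const}), the value computed in \cite{BBL}.

\begin{theorem}\label{thm:main}
Let $n\geq2$.
\begin{enumerate}
\item Every compact set $K\subset\RR^n$ satisfies
$\delta(K)\geq\delta(B)\,(|K|/|B|)^{1/n}$.
If $|K|>0$, equality holds if and only if $K$ is the union of a solid ellipsoid and a pluripolar set.
\item Every convex body $K\subset\RR^n$ satisfies
$\delta(K)\leq\delta(B)\,(|B|/|K^\#|)^{1/n}$.
Equality holds if and only if $K$ is an ellipsoid.
\end{enumerate}
\end{theorem}

\begin{proof}
The inequalities are (\ref{eq:lower}) and (\ref{eq:upper}), and ellipsoids give equality by affine invariance. Adding a pluripolar set changes neither $V_K^*$ (\cite{Kl}, Chapter 5) nor, by (\ref{eq:BB}), $\delta(K)$. It cannot decrease the volume, so it preserves equality in (1). The converse is part of Proposition \ref{prop:lower}.

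Suppose equality holds in (2). By Proposition \ref{prop:upper} we may assume that $\frac12(K-K)=B$, and then $\delta(K)=\delta(B)$. If $\mathcal E(a,b)\subset K$, then $\mathcal E(0,b)\subset\frac12(K-K)$. So Lemma \ref{lem:robin} gives $K_\rho\subset B_\rho$ and $\delta(K_\rho)=\delta(B_\rho)$. By Lemma \ref{lem:strict}, $K_\rho=B_\rho$. Thus, for every two-dimensional subspace $P\subset\RR^n$, the body $K$ contains a translate of the unit circle of $P$, say with center $a_P$. This gives
$$h_K(u)\geq a_P\cdot u+|u|\qquad(u\in P).$$
Since $h_K(u)+h_K(-u)=2|u|$, equality holds here. So $h_K(u)-|u|$ is linear on every plane, hence linear, and $K$ is a translate of $B$.
\end{proof}

\begin{corollary}\label{cor:free}
Every convex body $K\subset\RR^n$ satisfies
$$
\Bigl(\frac{|K|}{|B|}\Bigr)^{1/n}\leq\frac{\delta(K)}{\delta(B)}\leq4\Bigl(\frac{|K|}{|B|}\Bigr)^{1/n}.
$$
For symmetric $K$ the constant $4$ may be replaced by $2$.
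\end{corollary}

\begin{proof}
Let $C=\frac12(K-K)$. Kuperberg's inequality \cite{Ku} for symmetric bodies gives $|C|\,|C^\circ|\geq2^n\binom{2n}n^{-1}|B|^2\geq2^{-n}|B|^2$. Hence $|B|/|K^\#|\leq2^n|C|/|B|$. If $K$ is symmetric then $|C|=|K|$. In general $|C|\leq2^n|K|$, by the Rogers-Shephard inequality $|K-K|\leq\binom{2n}n|K|$ (see \cite{S}).
\end{proof}

\begin{example}\rm
In the plane, $\delta(K)^2/|K|$ equals $1/(2\pi e)\approx0.0585$ for an ellipse, $1/16=0.0625$ for a parallelogram, and $1/(2e^2)\approx0.0677$ for a triangle. The last value comes from \cite{BBL}.
\end{example}

We have not determined the best upper constant in Corollary \ref{cor:free}. The example suggests the following.

\begin{conjecture*}
Among convex bodies in $\RR^n$ of given volume, simplices have the greatest transfinite diameter. Among symmetric ones, parallelotopes do.
\end{conjecture*}

\section{Minkowski sums and the Robin indicatrix}

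By Lemma \ref{lem:robin}, the transfinite diameter of a real convex body is that of a circled convex body in $\CC^n$. For a circled convex body $A$ put
$$
A^*=\{\xi\in\CC^n:|\xi\cdot z|\leq1\hbox{ for all }z\in A\},\qquad\xi\cdot z=\sum\xi_jz_j.
$$
The following identity is closely related to Finski's comparison of injective and projective norms on symmetric powers \cite{F}, and we do not claim it as new. We give a direct proof with the Gauss map.

\begin{proposition}\label{prop:dual}
Every circled convex body $A\subset\CC^n$ satisfies $\delta(A)\,\delta(A^*)=e^{1-H_n}$.
\end{proposition}

\begin{proof}
By monotonicity and homogeneity, $\delta$ is continuous on circled convex bodies. So we may assume that the norm $p$ of $A$ is smooth away from $0$ and that $p^2$ is strongly convex. Let $p_t^2=(1-t)|z|^2+tp^2$ and $A_t=\{p_t\leq1\}$. Put $\rho_t=\log p_t$, and let $\tilde\rho_t$ be the logarithm of the norm of $A_t^*$. Both depend smoothly on $t$. Differentiating (\ref{eq:Rumely}) gives
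\begin{equation}\label{eq:var}
\frac d{dt}\log\delta(A_t)=-\int_{\PP^{n-1}}\dot\rho_t\,\omega_{A_t}^{n-1}=-\int_{\partial A_t}\dot\rho_t\,d\mu_t.
\end{equation}
Here $\mu_t$ is the equilibrium measure of $A_t$, given by the form $(2\pi)^{-n}d^c\rho_t\wedge(dd^c\rho_t)^{n-1}$ on $\partial A_t$. The same formula holds for $A_t^*$, with $\tilde\rho_t$ and a measure $\tilde\mu_t$.

The Gauss map $G=2(\partial\rho_t/\partial z_j)_j$ is a diffeomorphism of $\partial A_t$ onto $\partial A_t^*$. It satisfies $z\cdot G(z)=1$, and its inverse is the Gauss map of $A_t^*$. Now $d^c\rho_t=\Im(G\cdot dz)$. So the pullback of $d^c\tilde\rho_t$ by $G$ is
$$\Im(z\cdot dG)=-\Im(G\cdot dz)=-d^c\rho_t.$$
It follows that $G$ pushes $\mu_t$ forward to $\tilde\mu_t$. Furthermore, for $z\in\partial A_t$ we have $\rho_{t'}(z)+\tilde\rho_{t'}(G(z))\geq\log|z\cdot G(z)|=0$ for all $t'$, with equality at $t'=t$. Hence $\dot{\tilde\rho}_t\circ G=-\dot\rho_t$ for $0<t<1$. By (\ref{eq:var}), the product $\delta(A_t)\delta(A_t^*)$ is constant. Its value at $t=0$ is given by Theorem \ref{thm:known}(2).
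\end{proof}

\begin{theorem}\label{thm:bm}
If $K_0,K_1\subset\RR^n$ are convex bodies, then
$$\delta(K_0+K_1)\geq\delta(K_0)+\delta(K_1).$$
Equality forces the Robin indicatrices of $K_0$ and $K_1$ to be homothetic. For symmetric bodies, equality holds if and only if $K_0$ and $K_1$ are homothetic.
\end{theorem}

\begin{proof}
Put $\delta_i=\delta(K_i)$, $t=\delta_1/(\delta_0+\delta_1)$ and $A_i=\delta_i^{-1}(K_i)_\rho$, so that $\delta(A_i)=1$. Let $A=(1-t)A_0+tA_1$. Since $\mathcal E(a_0+a_1,b_0+b_1)\subset\mathcal E(a_0,b_0)+\mathcal E(a_1,b_1)$, Lemma \ref{lem:robin} gives
$$
(\delta_0+\delta_1)A=(K_0)_\rho+(K_1)_\rho\subset(K_0+K_1)_\rho.
$$
It is therefore enough to show that $\delta(A)\geq1$.

The norm of $A_i^*$ is $h_i(\xi)=\max_{z\in A_i}\Re(\xi\cdot z)$, and that of $A^*$ is $(1-t)h_0+th_1$. Hence
$$A^*\subset C:=\{h_0^{1-t}h_1^t\leq1\}.$$
For $C$, the quantity $\Delta_k^h$ is the supremum of $|\det(\xi_i^\alpha)|\prod_i(h_0^{1-t}h_1^t)(\xi_i)^{-k}$ over nonzero vectors $\xi_i$. Therefore $\Delta_k^h(C)\leq\Delta_k^h(A_0^*)^{1-t}\Delta_k^h(A_1^*)^t$. By Theorem \ref{thm:known}(2) and Proposition \ref{prop:dual},
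$$
\delta(A^*)\leq\delta(C)\leq\delta(A_0^*)^{1-t}\delta(A_1^*)^t=e^{1-H_n}.
$$
A second application of Proposition \ref{prop:dual} gives $\delta(A)\geq1$.

If equality holds in the theorem, then $\delta(A^*)=\delta(C)$, so $A^*=C$ by Lemma \ref{lem:strict}. The arithmetic and geometric means of $h_0$ and $h_1$ then agree, so $h_0=h_1$ and $A_0=A_1$. By Lemma \ref{lem:robin}, $K_\rho\cap\RR^n=\frac14(K-K)$ for any convex body $K$. So if $K_0$ and $K_1$ are symmetric, they are homothetic. Conversely, homothetic bodies give equality by Theorem \ref{thm:known}(1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} E. Bedford and B. A. Taylor, Plurisubharmonic functions with logarithmic singularities, \emph{Ann. Inst. Fourier} 38 (1988), 133--171.

\bibitem{BJZ} S. Benelkourchi, B. Jennane and A. Zeriahi, Polya's inequalities, global uniform integrability and the size of plurisubharmonic lemniscates, \emph{Ark. Mat.} 43 (2005), 85--112.

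\bibitem{BB} R. Berman and S. Boucksom, Growth of balls of holomorphic sections and energy at equilibrium, \emph{Invent. Math.} 181 (2010), 337--394.

\bibitem{BBL} T. Bloom, L. Bos and N. Levenberg, The transfinite diameter of the real ball and simplex, \emph{Ann. Polon. Math.} 106 (2012), 83--96.

\bibitem{B} C. Borell, Capacitary inequalities of the Brunn-Minkowski type, \emph{Math. Ann.} 263 (1983), 179--184.

\bibitem{Bo} L. Bos, On certain configurations of points in $\RR^n$ which are unisolvent for polynomial interpolation, \emph{J. Approx. Theory} 64 (1991), 271--280.

\bibitem{BLM1} D. Burns, N. Levenberg and S. Ma'u, Pluripotential theory for convex bodies in $\RR^N$, \emph{Math. Z.} 250 (2005), 91--111.

\bibitem{BLM2} D. Burns, N. Levenberg and S. Ma'u, Exterior Monge-Amp\`ere solutions, \emph{Adv. Math.} 222 (2009), 331--358.

\bibitem{BLM3} D. Burns, N. Levenberg and S. Ma'u, Extremal functions for real convex bodies, \emph{Ark. Mat.} 53 (2015), 203--236.

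\bibitem{D} P. Deift, \emph{Orthogonal Polynomials and Random Matrices: A Riemann-Hilbert Approach}, Courant Lecture Notes 3, 1999.

\bibitem{DR} L. DeMarco and R. Rumely, Transfinite diameter and the resultant, \emph{J. Reine Angew. Math.} 611 (2007), 145--161.

\bibitem{F} S. Finski, Submultiplicative norms and filtrations on section rings, arXiv:2210.03039.

\bibitem{J} M. J\c{e}drzejowski, The homogeneous transfinite diameter of a compact subset of $\CC^N$, \emph{Ann. Polon. Math.} 55 (1991), 191--205.

\bibitem{Kl} M. Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.

\bibitem{Kn} H. Knothe, Contributions to the theory of convex bodies, \emph{Michigan Math. J.} 4 (1957), 39--52.

\bibitem{KLS} R. Koekoek, P. Lesky and R. Swarttouw, \emph{Hypergeometric Orthogonal Polynomials and Their $q$-Analogues}, Springer, 2010.

\bibitem{Ku} G. Kuperberg, From the Mahler conjecture to Gauss linking integrals, \emph{Geom. Funct. Anal.} 18 (2008), 870--892.

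\bibitem{LP} M. Ledoux and I. Popescu, Mass transportation proofs of free functional inequalities, and free Poincar\'e inequalities, \emph{J. Funct. Anal.} 257 (2009), 1175--1221.

\bibitem{P} Ch. Pommerenke, \"Uber die Kapazit\"at der Summe von Kontinuen, \emph{Math. Ann.} 139 (1959), 127--132.

\bibitem{Rd} J. Radon, Zur mechanischen Kubatur, \emph{Monatsh. Math.} 52 (1948), 286--300.

\bibitem{Ra} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{Ru} R. Rumely, A Robin formula for the Fekete-Leja transfinite diameter, \emph{Math. Ann.} 337 (2007), 729--738.

\bibitem{RL} R. Rumely and C. F. Lau, Arithmetic capacities on $\PP^N$, \emph{Math. Z.} 215 (1994), 533--560.

\bibitem{S} R. Schneider, \emph{Convex Bodies: The Brunn-Minkowski Theory}, second edition, Cambridge University Press, 2014.

\bibitem{Z} V. P. Zaharjuta, Transfinite diameter, Chebyshev constants, and capacity for compacta in $\CC^n$, \emph{Math. USSR Sbornik} 25 (1975), 350--364.

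\end{thebibliography}

\end{document}
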